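\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\arsinh}{\operatorname{arsinh}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}}
\newcommand{\hd}[1]{\par\bigskip\noindent{\bf #1}\ }
\newcommand{\sub}[1]{\par\bigskip{\bf #1}\par\medskip}
\newcommand{\Pf}{\par\medskip{\it Proof}. }

\begin{document}

\title{Scalar Curvature and the Systole of Lens Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The round lens space $L(p,q)$ has scalar curvature $6$ and systole $2\pi/p$. We show that
this order of magnitude is not optimal: for every $p$ and for most $q$ there is a metric of
scalar curvature at least $6$ whose systole has order $p^{-\sqrt3/2}$. We also prove that no
metric with a nonzero Killing field does better. The exponent comes from a length estimate
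for curves in the hyperbolic plane.
\end{abstract}

{\bf Introduction}

\bigskip

The systole $\sys(M,g)$ of a closed Riemannian manifold is the length of its shortest
noncontractible loop. On a three dimensional lens space, a positive lower bound for the
scalar curvature $R$ bounds the systole by a constant. This follows from the width estimates
of Gromov-Lawson [GL]. For $\R P^3$ the best constant was found by
Bray-Brendle-Eichmair-Neves [BBEN]: if $R\geq 6$ then $\sys\leq\pi$, with equality only for
the round metric.

The round metric on $L(p,q)$ has $R=6$ and $\sys=2\pi/p$. In view of the case $p=2$, it is
natural to ask whether $R\geq 6$ always forces $\sys\leq C/p$. In this paper we answer this
question in the negative, and we find the correct power of $p$ for metrics with a
continuous symmetry.

To state the results, let $p\geq 2$ and $q$ be coprime, let $qq^*\equiv 1\pmod p$, and write
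$\|t\|$ for the distance from $t$ to $\Z$. Set
\[
D(p,q)=\min_{j\geq 1,\ p\nmid j}\ j^3\min\{\|jq/p\|,\ \|jq^*/p\|\}\ \in\ (0,1/2]. \tag{0.1}
\]
Throughout, $c$ and $C$ are positive absolute constants which may change from line to line,
and $X\asymp Y$ means $cX\leq Y\leq CX$.

\hd{Theorem 0.1.} {\it Every lens space $L(p,q)$ carries a smooth metric $g$, invariant
under a two-torus, such that $R_g\geq 6$ and
\[
\sys(L(p,q),g)\geq c\,D(p,q)^{1/4}\,p^{-\sqrt3/2}. \tag{0.2}
\]}

The arithmetic factor is seldom small. Let $\varphi$ be Euler's function.

\hd{Corollary 0.2.} {\it For every $p\geq2$ there is a $q$ such that $L(p,q)$ has a metric
with $R\geq 6$ and $\sys\geq c\,p^{-\sqrt3/2}$. For fixed $0<\varepsilon<1$ and
$p\to\infty$, a metric with $R\geq6$ and $\sys\geq c\,\varepsilon^{1/4}p^{-\sqrt3/2}$ exists
for all but at most $(5\varepsilon+o(1))\varphi(p)$ of the residues $q$.}

\bigskip

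Our second result shows that the exponent cannot be improved in the presence of any
continuous symmetry.

\hd{Theorem 0.3.} {\it Let $(M,g)$ be a closed three-manifold whose fundamental group is
cyclic of order $p\geq 2$. If $R_g\geq 6$ and $g$ has a nonzero Killing field, then
\[
\sys(M,g)\leq C\,p^{-\sqrt3/2}. \tag{0.3}
\]}

Thus, among all lens spaces of order $p$ with $R\geq6$ and infinite isometry group, the
supremum of the systole is $\asymp p^{-\sqrt3/2}$. We expect (0.3) to hold without the
Killing field, but we do not prove this. For general metrics our result is the lower bound
only.

The exponent has the following origin. A torus invariant metric is a one parameter family of
flat tori, and their conformal classes trace a curve in the hyperbolic plane. The topology
forces this curve to travel a distance $2\log p$. The bound on $R$ lets it travel at most
$2/\sqrt3$ per unit change of $\log|H|$, where $H$ is the mean curvature of the tori. Since
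$H$ need only be followed from about $1/\sys$ down to about $-1/\sys$, one obtains
$2\log p\leq\frac{4}{\sqrt3}\log(1/\sys)+C$. Theorem 0.1 realizes equality in this estimate.
For Theorem 0.3 we average a circle invariant metric in conformal coordinates on the orbit
space, and show that the averaging costs only a bounded factor.

We know of no earlier family of metrics with $R\geq6$ on lens spaces for which $p\cdot\sys$
is unbounded. Among related results, Richard [R] bounds the injectivity radius of
three-manifolds of positive scalar curvature, with the lens spaces of odd order as an
exception. Xu [X] asks how the $\pi_2$-systole behaves on connected sums of lens spaces, and
He-Li [HL] construct metrics which bound it from below.

Several ingredients below are known. The middle part of our model metric is a time slice of
one of the Kasner type space-times of Linet [L] and Tian [Ti]. The differential inequality of
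Section 2, without its shear term, is the one behind Gromov's band width estimate [G].
Proposition 2.2 (2) is the torus invariant form of an inequality of Brendle-Hung
[BH, Theorem 1.4]. That one can change the length of a closed curve at small cost in scalar
curvature is the idea of the drawstrings of Kazaras-Xu [KX], who shorten the curve where we
lengthen it. Averaging in conformal coordinates goes back to Loewner, and the integrability
argument in Lemma 3.2 is that of Brezis-Merle [BM].

Here is the plan. Section 1 contains the construction and proves Theorem 0.1 and
Corollary 0.2. Section 2 establishes the estimates for families of flat tori. Theorem 0.3 is
proved in Section 3 for circle actions without fixed points, and in Section 4 for circle
actions with fixed points.

\section{Lens spaces with large systole}

We recall the scalar curvature of a doubly warped metric in a) and define the model metric in
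b). Its systole is estimated in c), and in d) we count the residues $q$ for which the
estimate is effective.

\sub{a). Doubly warped metrics}

Write the points of $S^3\subset\mathbb{C}^2$ as $(e^{ix}\cos\theta,\,e^{iy}\sin\theta)$ with
$0\leq\theta\leq\pi/2$. Then $L(p,q)$ is the quotient of $S^3$ by the translation
$(x,y)\mapsto(x+2\pi/p,\,y+2\pi q/p)$. Consider metrics
\[
dr^2+a(r)^2dx^2+b(r)^2dy^2, \tag{1.1}
\]
where $r$ is an increasing function of $\theta$. Their scalar curvature is
$-2(a''/a+b''/b+a'b'/ab)$. In terms of $V=\log(ab)$ and $B=\log(a/b)$ this reads
\[
R=-2V''-\tfrac32V'^2-\tfrac12B'^2. \tag{1.2}
\]

\sub{b). The model metric}

Set
\[
\kappa=\frac1{\sqrt3},\quad \alpha=\frac13-\kappa,\quad \beta=\frac13+\kappa,\quad
\delta=p^{-\sqrt3/2},\quad \theta_0=\arctan\delta , \tag{1.3}
\]
so that $\delta^{-2\kappa}=p$. Define $\lambda$ by
$\lambda\sin^\beta\theta_0\cos^\alpha\theta_0=\sin\theta_0$.

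\hd{Definition 1.1.} The metric $g_0$ is the metric (1.1) given by
\[
\begin{array}{llll}
dr=d\theta, & a=p\delta\cos\theta, & b=\sin\theta, & \theta\leq\theta_0,\\[2pt]
dr=\frac23d\theta, & a=\lambda\sin^\alpha\theta\cos^\beta\theta, &
b=\lambda\sin^\beta\theta\cos^\alpha\theta, & \theta_0\leq\theta\leq\frac\pi2-\theta_0,\\[2pt]
dr=d\theta, & a=\cos\theta, & b=p\delta\sin\theta, & \theta\geq\frac\pi2-\theta_0 .
\end{array}
\]

On the middle interval $a/b=(\tan\theta)^{-2\kappa}$, which equals $p$ at $\theta_0$. Hence
$a$ and $b$ are continuous. The metric is smooth near the two circles $\theta=0$ and
$\theta=\pi/2$. Across the two junctions we use $r$ as the smooth coordinate.

\hd{Proposition 1.2.} {\it The metric $g_0$ is a uniform limit of smooth metrics of the form
(1.1) with $R\geq6$.}

\Pf On all three intervals $dV/dr=2\cot2\theta$. Thus $V$ is $C^{1,1}$ and $B$ is Lipschitz
across the junctions. On the outer intervals $V''=-4/\sin^22\theta$ and
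$B'^2=4/\sin^22\theta$. On the middle one $V''=-6/\sin^22\theta$ and
$B'^2=12/\sin^22\theta$. In both cases (1.2) gives $R=6$.

Let $\rho_\epsilon$ be a mollifier in $r$, and let $\chi$ be a cut-off function which equals
$1$ near the junctions and vanishes near the two ends. Replace $V$ by
$V+\chi(\rho_\epsilon*V-V)$, and likewise for $B$. Near the junctions the new metric has
$R\geq6$ by Jensen's inequality, since (1.2) is linear in $V''$ and concave in $V'$ and $B'$.
Elsewhere it converges to $g_0$ in $C^2$ as $\epsilon\to0$. So $R\geq6-o(1)$ everywhere, and
we rescale by a factor $1-o(1)$. \qed

\sub{c). The systole of the model metric}

\hd{Proposition 1.3.} {\it If $\delta\leq1/10$, then
$\sys(L(p,q),g_0)\geq c\,D(p,q)^{1/4}\delta$.}

\Pf Lift a noncontractible loop of length $\Lambda$ to a path in $S^3$, starting at the level
$\theta=\theta_1$. Exchanging the two complex coordinates preserves $g_0$ and replaces $q$ by
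$q^*$, so we may assume $\theta_1\leq\pi/4$. We may also assume $\Lambda\leq\delta/10$. Then
$|\theta-\theta_1|\leq\frac32\Lambda\leq\theta_0/5$ along the path.

Suppose that $\theta_1\leq\frac34\theta_0$. The path then stays in the region
$\theta\leq\theta_0$, where $a\geq p\delta/2$, and $x$ changes along it by at least $2\pi/p$.
This gives $\Lambda\geq\pi\delta$, a contradiction.

Hence $\theta_1\geq\frac34\theta_0$. Along the path we then have $\theta\asymp\theta_1$ and
$\theta_0/2\leq\theta\leq1$. With $t=\theta_1/\delta$, Definition 1.1 shows that
\[
a\asymp p\,\delta\,t^\alpha,\qquad b\asymp\delta\,t^\beta \tag{1.4}
\]
there. The coordinates $(x,y)$ change by $\frac{2\pi}{p}(j,k)$, where $j,k$ are integers with
$p\nmid j$ and $k\equiv qj\pmod p$. Therefore
\[
\Lambda\geq c\,\delta\Big(t^\alpha|j|+t^\beta\frac{|k|}{p}\Big). \tag{1.5}
\]
Now use $X+Y\geq X^{(1+\kappa)/2}Y^{(1-\kappa)/2}$. The powers of $t$ cancel, because
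$\alpha(1+\kappa)+\beta(1-\kappa)=\frac23-2\kappa^2=0$. Since
$(1+\kappa)/(1-\kappa)=2+\sqrt3>3$ and $(1-\kappa)/2<1/4$, we get
\[
\Lambda\geq c\,\delta\,\big(|j|^{2+\sqrt3}\,\|jq/p\|\big)^{(1-\kappa)/2}
\geq c\,\delta\,D(p,q)^{1/4}. \tag{1.6}
\]
This proves the proposition. \qed

\medskip

Propositions 1.2 and 1.3 give Theorem 0.1 when $\delta\leq1/10$. Only finitely many lens
spaces remain, and for these we take the round metric and decrease $c$.

\sub{d). Counting residues}

{\it Proof of Corollary 0.2}. We count the units $q$ modulo $p$ for which
$\|jq/p\|<\varepsilon j^{-3}$ for some $j\geq1$ with $p\nmid j$. As $\|jq/p\|\geq1/p$, only
$j\leq p^{1/3}$ can occur. For a given $j$, the residue $q$ lies in one of $j$ arcs of length
$2\varepsilon pj^{-4}$ in $\R/p\Z$. By inclusion and exclusion, an arc of length $X$ contains
at most $X\varphi(p)/p+d(p)$ units, where $d(p)$ is the number of divisors of $p$. The total
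count is thus at most
\[
2\varepsilon\varphi(p)\sum_{j\geq1}j^{-3}+p^{2/3}d(p)\leq
\big(\tfrac52\varepsilon+o(1)\big)\varphi(p). \tag{1.7}
\]
The same bound applies to $q^*$. So $D(p,q)\geq\varepsilon$ for all but at most
$(5\varepsilon+o(1))\varphi(p)$ units, which proves the second assertion. The first follows
by taking $\varepsilon=1/10$ for large $p$, and the round metric for the remaining $p$. \qed

\section{Flat tori and the hyperbolic plane}

This section deals only with functions of one variable. The two basic estimates are proved in
a). In b) we rewrite their hypothesis in the form in which it will arise later.

\sub{a). Admissible families}

For $\zeta$ in the upper half plane, let
\[
Q_\zeta(m,n)=\frac{|m\zeta+n|^2}{\im\zeta},\qquad (m,n)\in\R^2 .
\]
This quadratic form has determinant one. For fixed $\xi\neq0$ the function
$\zeta\mapsto\log Q_\zeta(\xi)$ is a Busemann function, so it is $1$-Lipschitz for the
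hyperbolic distance $d_{\mathbb H}$. By Hadamard's inequality it follows that
\[
\det(\xi_1,\xi_2)^2\leq Q_{\zeta_1}(\xi_1)\,Q_{\zeta_2}(\xi_2)\,
e^{d_{\mathbb H}(\zeta_1,\zeta_2)}. \tag{2.1}
\]

Let $V(r)$ and $\zeta(r)$ be smooth functions on an interval. They define a family of flat
metrics $|\xi|^2=e^{V}Q_\zeta(\xi)$. Put $H=dV/dr$, and let $s=|d\zeta/dr|/\im\zeta$ be the
hyperbolic speed.

\hd{Definition 2.1.} The family is {\it admissible} if
\[
-\frac{dH}{dr}\geq\frac34H^2+\frac14s^2+3. \tag{2.2}
\]

For the metrics (1.1) one has $s=|B'|$, and by (1.2) this is the condition $R\geq6$.

\hd{Proposition 2.2.} {\it In an admissible family $H$ is decreasing, and the following
hold.

(1). For $r_1\leq r_2$,
\[
d_{\mathbb H}(\zeta(r_1),\zeta(r_2))\leq\frac{2}{\sqrt3}
\Big(\arsinh\frac{H(r_1)}2-\arsinh\frac{H(r_2)}2\Big). \tag{2.3}
\]

(2). For fixed $\xi\neq0$, the function $|H|\,|\xi|$ is nonincreasing where $H>0$ and
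nondecreasing where $H<0$.}

\Pf By the inequality between the arithmetic and geometric means, the right side of (2.2) is
at least $\frac{\sqrt3}2s\sqrt{H^2+4}$. Dividing by $\sqrt{H^2+4}$ and integrating gives
(2.3).

For (2), note that $\frac{d}{dr}\log|\xi|\leq(H+s)/2$. Where $H>0$, we have
\[
\frac{d}{dr}\log H\leq-\frac{3H^2+s^2}{4H}\leq-\frac{H+s}{2}.
\]
The case $H<0$ follows by reversing $r$. \qed

\hd{Corollary 2.3.} {\it Let $p\geq2$ and $r_1\leq r_2$. If an admissible family satisfies
$d_{\mathbb H}(\zeta(r_1),\zeta(r_2))\geq2\log p$, $H(r_1)\leq h$ and $H(r_2)\geq-h$, then
$h\geq\frac12p^{\sqrt3/2}$.}

\Pf By (2.3), $h\geq2\sinh(\frac{\sqrt3}{2}\log p)=p^{\sqrt3/2}-p^{-\sqrt3/2}$. \qed

\sub{b). The conformal parameter}

From now on primes denote derivatives in a variable $\sigma$.

\hd{Lemma 2.4.} {\it Let $\Theta\geq1$ be a constant, and let $U,\Psi,\tau$ be smooth
functions of $\sigma$ with
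\[
-(U+\Psi)''\geq\Psi'^2+\frac{e^{2\Psi-2U}}{4\Theta^2}\,\tau'^2+3e^{2U}. \tag{2.4}
\]
Set $dr=e^Ud\sigma$, $V=U+\Psi$ and $\zeta=\tau+i\Theta e^{U-\Psi}$. Then this family is
admissible, $H=e^{-U}V'$, and
\[
|(m,n)|^2=\Theta e^{2U}m^2+\Theta^{-1}e^{2\Psi}(m\tau+n)^2. \tag{2.5}
\]}

\Pf Put $\eta=U-\Psi$, and let a subscript denote $d/dr$. Then $V''=e^{2U}(H_r+U_rH)$,
$U_r=(H+\eta_r)/2$ and $\Psi_r=(H-\eta_r)/2$. Hence
$U_rH+\Psi_r^2=\frac34H^2+\frac14\eta_r^2$. As $s^2=\eta_r^2+\Theta^{-2}e^{-2\eta}\tau_r^2$,
dividing (2.4) by $e^{2U}$ gives (2.2). Formula (2.5) follows from the definitions. \qed

\section{Circle actions without fixed points}

Let $(M,g)$ be as in Theorem 0.3. Its isometry group is a compact Lie group of positive
dimension, so some circle acts effectively by isometries. Let $X$ be the generator of period
$2\pi$. Where $X\neq0$, put $e^\psi=|X|$ and $\vartheta=g(X,\cdot)/|X|^2$. Since $\pi_1(M)$
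is finite, $M$ is orientable. We use the standard description of circle actions on
three-manifolds, for which see [O].

In this section we assume that $X$ has no zeros. We describe the quotient in a), prove an
integrability lemma in b), and construct an admissible family in c). The proof of (0.3) is
completed in d).

\sub{a). The orbit space}

The quotient $\Sigma=M/S^1$ is a closed orientable orbifold with cone points. Its orbifold
fundamental group is a quotient of $\pi_1(M)$, hence finite cyclic. Therefore $\Sigma$ is a
sphere with two marked points $P_1,P_2$ of orders $1\leq N_1\leq N_2$, and no other cone
points. A marked point of order one may be chosen freely.

Identify $\Sigma\setminus\{P_1,P_2\}$ conformally with the cylinder
$\R\times(\R/2\pi\Z)$, with coordinates $(\sigma,y)$ and with $P_1$ at $\sigma=-\infty$. Over
the cylinder the circle bundle is trivial. We fix a fiber coordinate $z\in\R/2\pi\Z$ and write
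\[
g=e^{2u}(d\sigma^2+dy^2)+e^{2\psi}\vartheta^2,\qquad \vartheta=dz+A,\qquad
dA=F\,d\sigma\wedge dy . \tag{3.1}
\]
The operators $\Delta,\nabla$ and all integrals refer to the flat metric of the cylinder. A
bar denotes the mean over a circle $\sigma={\rm const}$. The Kaluza-Klein formula for the
scalar curvature of (3.1) is
\[
\tfrac12e^{2u}R=-\Delta(u+\psi)-|\nabla\psi|^2-\tfrac14e^{2\psi-2u}F^2 .
\]
Thus, with $v=u+\psi$, the hypothesis $R\geq6$ becomes
\[
\nu:=-\Delta v\ \geq\ |\nabla\psi|^2+\tfrac14e^{2\psi-2u}F^2+3e^{2u}. \tag{3.2}
\]

Near $P_1$, the function $e^{(\sigma+iy)/N_1}$ is a conformal coordinate on a slice of the
action. Both $u-\sigma/N_1$ and $\psi$ are smooth functions of this coordinate. The same holds
at $P_2$ with $\sigma$ reversed. In particular $v-\bar v$ and $\nu$ are bounded, $\bar v'$
decreases from $1/N_1$ to $-1/N_2$, and
\[
\int\nu=2\pi\Big(\frac1{N_1}+\frac1{N_2}\Big)\leq4\pi . \tag{3.3}
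\]

We label a loop over the cylinder by its winding numbers $(m,n)\in\Z^2$ in $y$ and $z$. Let
$2\pi\tau_0(\sigma)$ be the integral of $A$ over the circle at $\sigma$, so that
$\tau_0'=\bar F$. Over this circle, a loop of class $(m,n)$ satisfies
$\oint\vartheta=2\pi(m\tau_0+n)$. The boundary of a slice at $P_i$ has a primitive class
$\xi_i=(N_i,n_i)$. Since $\vartheta$ is smooth on $M$, Stokes' theorem on the slice gives
\[
N_i\tau_0+n_i=O(e^{-2|\sigma|/N_i})\quad\text{near }P_i . \tag{3.4}
\]
By van Kampen's theorem,
\[
\pi_1(M)=\Z^2/\langle\xi_1,\xi_2\rangle,\qquad|\det(\xi_1,\xi_2)|=p. \tag{3.5}
\]

\hd{Proposition 3.1.} {\it (1). If $N_2\leq2$, then $\sys(M,g)\leq C/p$.

(2). If $N_2\geq3$, the marked points can be chosen so that the integral of $\nu$ over every
disc of radius $1/10$ in the cylinder is at most $7\pi/4$.}

\Pf (1). By (3.4) and (3.5), $|\int F|=2\pi p/(N_1N_2)\geq\pi p/2$. By (3.2) and (3.3),
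\[
\Big(\int F\Big)^2\leq\int e^{2\psi-2u}F^2\cdot\int e^{2u-2\psi}
\leq16\pi\cdot\frac{4\pi}{3}\,\sup e^{-2\psi}.
\]
Hence some regular orbit has length at most $C/p$. The quotient of $\pi_1(M)$ by the class of
this orbit has order $\gcd(N_1,N_2)\leq2$. If this order is $2$, then $n_1,n_2$ are odd and
$4$ divides $p$. So the orbit is noncontractible in all cases.

(2). If $N_1\geq2$, the integral (3.3) is at most $5\pi/3$, and there is nothing to prove.
Let $N_1=1$, and identify $\Sigma\setminus\{P_2\}$ conformally with $\mathbb C$. The measure
$\nu\,d\sigma dy$ equals $(K_\Sigma-\Delta_\Sigma\psi)\,d{\rm vol}_\Sigma$, so it does not
depend on $P_1$. It has no atoms, and its total mass lies between $2\pi$ and $3\pi$. Choose a
disc $D_0\subset\mathbb C$ of least radius $\varrho$ among those of mass at least $7\pi/4$,
and take its center as $P_1=0$.

A disc of radius $1/10$ in the cylinder, centered at a point $w\in\mathbb C$, lies in the
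Euclidean disc of radius $0.11|w|$ about $w$. If $|w|<2\varrho$, its mass is less than
$7\pi/4$ by the choice of $\varrho$. If $|w|\geq2\varrho$, it is disjoint from $D_0$ and has
mass at most $5\pi/4$. \qed

\medskip

Part (1) is stronger than (0.3). For the rest of this section we therefore assume
$N_2\geq3$, with the marked points chosen as in part (2).

\sub{b). An integrability lemma}

The function
\[
G(\sigma,y)=-\frac1{2\pi}\log\big|1-e^{-|\sigma|+iy}\big|
=\frac1{2\pi}\sum_{k\geq1}\frac{e^{-k|\sigma|}\cos ky}{k}
\]
is integrable on the cylinder. For bounded $f$, the convolution $G*f$ is bounded, has zero
mean on each circle, and satisfies $-\Delta(G*f)=f-\bar f$. Since a bounded harmonic function
on the cylinder is constant, we have
\[
v-\bar v=G*\nu. \tag{3.6}
\]
Write $Z_\sigma=[\sigma-1,\sigma+1]\times(\R/2\pi\Z)$. We state the next lemma in a form
which will also serve in Section 4.

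\hd{Lemma 3.2.} {\it Let $\omega\geq0$ be a function on the cylinder whose total integral is
at most $4\pi$ and whose integral over each disc of radius $1/10$ is at most $7\pi/4$. Let
$u,\psi$ be smooth functions on $Z_\sigma$, and let $v=u+\psi$. Suppose that on $Z_\sigma$,
\[
\int_{Z_\sigma}|\nabla\psi|^2\leq4\pi,\qquad|\bar v'|\leq1,\qquad
v-\bar v\leq G*\omega+C_0 .
\]
Then $\bar u$ and $\bar\psi$ vary by at most $C$ on $[\sigma-1,\sigma+1]$. With
$u_0=u-\bar u(\sigma)$ and $\psi_0=\psi-\bar\psi(\sigma)$, one has
\[
\int_{Z_\sigma}\big(e^{u_0}+e^{\psi_0}+e^{2u_0-2\psi_0}\big)\leq C_1, \tag{3.7}
\]
where $C_1$ depends only on $C_0$.}

\Pf The first assertion follows from $|\bar v'|\leq1$ and $\int\bar\psi'^2d\sigma\leq2$. In
particular $\psi_0$ has bounded mean and bounded Dirichlet integral on $Z_\sigma$. By
Trudinger's inequality [Tr], $\int_{Z_\sigma}e^{\ell|\psi_0|}$ is then bounded by a constant
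depending only on $\ell$, for every $\ell>0$.

Cover $Z_\sigma$ by a bounded number of discs of radius $1/20$. Let $D_1$ be one of them, and
let $D_2$ be the concentric disc of radius $1/10$. Put $m=\int_{D_2}\omega$. We have
$G(w)\leq\frac1{2\pi}\log^+(1/|w|)+C$, where $|w|$ is the distance to the origin. So
$v_0=u_0+\psi_0$ satisfies, for $w\in D_1\cap Z_\sigma$,
\[
v_0(w)\leq\frac1{2\pi}\int_{D_2}\log\frac1{|w-w'|}\,\omega(w')\,dw'+C_0+C .
\]
If $m=0$, then $v_0$ is bounded above there. Otherwise Jensen's inequality gives
\[
e^{11v_0(w)/5}\leq Ce^{11C_0/5}\int_{D_2}|w-w'|^{-11m/10\pi}\,\frac{\omega(w')}{m}\,dw' .
\]
Since $11m/10\pi\leq77/40<2$, integration in $w$ bounds $\int_{Z_\sigma}e^{11v_0/5}$. Finally
$e^{u_0}=e^{v_0}e^{-\psi_0}$ and $e^{2u_0-2\psi_0}=e^{2v_0}e^{-4\psi_0}$, so (3.7) follows
from H\"older's inequality. \qed

\medskip

By (3.2), (3.3), (3.6) and Proposition 3.1, the lemma applies for every $\sigma$, with
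$\omega=\nu$ and $C_0=0$.

\sub{c). The averaged tori}

Fix a smooth probability density $\rho$ on $\R$ with support in $(-1,1)$, and write
$\langle f\rangle=\rho*\bar f$. Set
\[
U=\langle u\rangle,\qquad\Psi=\langle\psi\rangle,\qquad\tau=\rho*\tau_0 .
\]
By Lemma 3.2, $U-\bar u$ and $\Psi-\bar\psi$ are bounded by $C$, and there is an absolute
constant $\Theta\geq1$ with $\langle e^{2u-2\psi}\rangle\leq\Theta^2e^{2U-2\Psi}$. Hence
\[
\tau'^2=\langle F\rangle^2\leq\Theta^2e^{2U-2\Psi}\,\langle e^{2\psi-2u}F^2\rangle .
\]
Also $\langle|\nabla\psi|^2\rangle\geq\Psi'^2$ and $\langle e^{2u}\rangle\geq e^{2U}$.
Averaging (3.2) therefore gives (2.4). By Lemma 2.4 we obtain an admissible family, whose
norms we denote by $|\cdot|_\sigma$.

These norms control the lengths of actual loops.

\hd{Proposition 3.3.} {\it For every $\sigma$, each class $\xi\in\Z^2$ is represented by a
loop in $M$ of length at most $C|\xi|_\sigma$.}

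\Pf By (3.7) there is a $t\in[\sigma-1,\sigma+1]$ such that, on the circle at $t$,
\[
\oint e^u\,dy\leq Ce^{U(\sigma)},\qquad\min e^\psi\leq Ce^{\Psi(\sigma)} .
\]
Let $\xi=(m,n)$. Start over a point where this minimum is attained, follow the horizontal
lift of the circle $m$ times, and close up along the orbit so as to obtain the class $(m,n)$.
The resulting loop has length at most
\[
C\big(|m|\,e^{U(\sigma)}+e^{\Psi(\sigma)}\,|m\tau_0(t)+n|\big). \tag{3.8}
\]
Moreover, by (3.2), (3.3) and (3.7),
\[
|\tau_0(t)-\tau(\sigma)|\leq\frac1{2\pi}\int_{Z_\sigma}|F|
\leq C\Big(\int_{Z_\sigma}e^{2u-2\psi}\Big)^{1/2}\leq Ce^{U(\sigma)-\Psi(\sigma)}.
\]
Comparing (3.8) with (2.5) finishes the proof. \qed

\sub{d). Proof of Theorem 0.3 in the absence of fixed points}

As $\sigma\to-\infty$, we have $V'\to1/N_1$ and $e^U\asymp_g e^{\sigma/N_1}$, where the
constants may depend on $g$, while $\Psi$ stays bounded. By (2.5) and (3.4),
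$|\xi_1|_\sigma^2=(1+o(1))\,\Theta N_1^2e^{2U}$. Consequently
$H|\xi_1|_\sigma\to\sqrt\Theta$ and $Q_\zeta(\xi_1)\to0$. Similarly
$-H|\xi_2|_\sigma\to\sqrt\Theta$ and $Q_\zeta(\xi_2)\to0$ as $\sigma\to+\infty$.
Proposition 2.2 (2) now gives, for all $\sigma$,
\[
H\,|\xi_1|_\sigma\leq\sqrt\Theta,\qquad-H\,|\xi_2|_\sigma\leq\sqrt\Theta . \tag{3.9}
\]

By (2.1) and (3.5), $Q_\zeta(\xi_1)Q_\zeta(\xi_2)\geq p^2$ everywhere. So there is a smallest
$\sigma_1$ at which $Q_\zeta(\xi_1)=1$ and a largest $\sigma_2$ at which $Q_\zeta(\xi_2)=1$,
and $\sigma_1<\sigma_2$. Using (2.1) again,
\[
d_{\mathbb H}(\zeta(\sigma_1),\zeta(\sigma_2))\geq2\log p. \tag{3.10}
\]

Complete $\xi_1$ to a basis $\xi_1,\xi$ of $\Z^2$. After adding a multiple of $\xi_1$ to
$\xi$, we have $Q_{\zeta(\sigma_1)}(\xi)\leq5/4$, since this form has determinant one and
takes the value $1$ on $\xi_1$. By (3.5), $\xi$ generates $\pi_1(M)$. Proposition 3.3 thus
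gives $\sys(M,g)\leq C|\xi_1|_{\sigma_1}$. In the same way
$\sys(M,g)\leq C|\xi_2|_{\sigma_2}$. Together with (3.9), this yields
\[
H(\sigma_1)\leq\frac{C}{\sys(M,g)},\qquad H(\sigma_2)\geq-\frac{C}{\sys(M,g)}. \tag{3.11}
\]
Now (0.3) follows from (3.10), (3.11) and Corollary 2.3. \qed

\section{Circle actions with fixed points}

We now suppose that $X$ vanishes somewhere. The twisting term in (3.2) is no longer needed,
but $\nu$ has infinite integral and (3.6) must be replaced. We set up the problem in a),
recover the hypothesis of Lemma 3.2 in b), and finish the proof in c).

\sub{a). The orbit space}

The fixed set is a union of circles, and these form the boundary of the orbifold
$\Sigma=M/S^1$. The regular orbits are contractible, so $\pi_1(M)$ is the orbifold fundamental
group of $\Sigma$, which is a free product of cyclic groups. Hence $\Sigma$ is a disc with
exactly one cone point $P$, of order $p$. A loop which winds $m$ times around $P$ is
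noncontractible when $p\nmid m$.

Identify $\Sigma\setminus\{P\}$ conformally with the half cylinder $\sigma\leq0$. Formulas
(3.1) and (3.2) hold for $\sigma<0$, and $\bar v'\to1/p$ as $\sigma\to-\infty$. The quotient
metric, and hence $u$, is smooth up to $\sigma=0$. The function $e^\psi$ is smooth up to the
boundary, where it vanishes and has gradient of length one in the quotient metric. Therefore
\[
w:=\psi-\log|\sigma|\ \text{ is smooth up to }\sigma=0,\quad\text{and }w=u\text{ there}.
\tag{4.1}
\]

In this section we put $U=\bar u$, $\Psi=\bar\psi$, $V=U+\Psi$ and $\eta=U-\Psi$. Averaging
(3.2) gives (2.4) with $\tau=0$ and $\Theta=1$. We thus have an admissible family with
$\zeta=ie^\eta$. For $\xi=(0,1)$ one has $-H|\xi|=-V'e^{-\eta}$, which tends to $1$ as
$\sigma\to0$ by (4.1). By Proposition 2.2 (2) and the concavity of $V$,
\[
-e^\eta\leq V'\leq1/p\quad\text{for all }\sigma<0. \tag{4.2}
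\]

The function $\eta$ tends to $-\infty$ as $\sigma\to-\infty$ and to $+\infty$ as
$\sigma\to0$. Choose $d>0$ with $\eta(-d)=-2$, and let $\omega$ equal $\nu$ for
$\sigma\leq-d$ and zero elsewhere. By (4.2), $|V'|\leq1/2$ for $\sigma\leq-d$, and
\[
\int\omega\leq2\pi\big(\tfrac12+e^{-2}\big)<\frac{7\pi}4. \tag{4.3}
\]

\sub{b). The contribution of the boundary}

\hd{Proposition 4.1.} {\it For $\sigma\leq-d-1$ one has $|v-\bar v-G*\omega|\leq C$.}

\Pf By (3.2),
\[
\mu:=\nu-\frac{2\,\partial_\sigma\psi}{\sigma}+\frac1{\sigma^2}\ \geq\ |\nabla w|^2 .
\]
The function $E=\eta-\sigma V'+\log|\sigma|$ satisfies $E'=\sigma\bar\mu$. By (4.1) it tends
to $-1$ as $\sigma\to0$. Hence
\[
0\leq\int_{-d}^0|\sigma|\,\bar\mu\,d\sigma=E(-d)+1\leq-1+\frac d2+\log d\leq2d . \tag{4.4}
\]
In particular $d>1$.

For $k\geq1$, let $f_k(\sigma)$ denote the mean of $fe^{-iky}$ over the circle. We claim that
\[
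|v_k(-d)|\leq C. \tag{4.5}
\]
The function $v_k$ is bounded, solves $-v_k''+k^2v_k=\nu_k$, and has $v_k(0)=2w_k(0)$ by
(4.1). The Dirichlet Green function of this equation with pole at $-d$ is at most $1/2$ for
$\sigma\leq-d$. For $-d\leq\sigma\leq0$ it equals $e^{-kd}|\sigma|S(k|\sigma|)$, where
$S(x)=\sinh x/x$. Now use $\nu_k=\mu_k+2w_k'/\sigma$ and
$w_k(0)=\psi_k(-d)+\int_{-d}^0w_k'\,d\sigma$. Green's formula gives
\begin{align*}
|v_k(-d)|\ \leq\ &\frac12\int_{-\infty}^{-d}\bar\nu\,d\sigma+2|\psi_k(-d)|
+e^{-kd}\int_{-d}^0S(k|\sigma|)\,|\sigma|\,\bar\mu\,d\sigma\\
&+2e^{-kd}\int_{-d}^0\big(S(k|\sigma|)-1\big)\,|w_k'|\,d\sigma .
\end{align*}

The first term is at most $1$ by (4.3). For the second, $\psi_k\to0$ as $\sigma\to-\infty$,
so
\[
|\psi_k(-d)|^2\leq\int_{-\infty}^{-d}\big(|\psi_k'|^2+k^2|\psi_k|^2\big)d\sigma
\leq\int_{-\infty}^{-d}\bar\nu\,d\sigma\leq1 .
\]
The function $S$ is increasing, and $e^{-kd}S(kd)\leq1/(2d)$. So the third term is at most
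$1$ by (4.4). By convexity, $S(k|\sigma|)-1\leq(|\sigma|/d)\,S(kd)$. Since
$|w_k'|^2\leq\bar\mu$, the last term is at most
\[
\frac1{d^2}\int_{-d}^0|\sigma|\,|w_k'|\,d\sigma
\leq\frac1{d^2}\Big(\frac{d^2}2\Big)^{1/2}(2d)^{1/2}\leq1 .
\]
This proves (4.5).

On $\sigma<-d$, the real function $v-\bar v-G*\omega$ is bounded and harmonic, with zero mean
on each circle. By (4.3) and (4.5), its Fourier coefficients at $\sigma=-d$ are at most $C$.
Its $k$-th coefficient at $\sigma\leq-d-1$ is therefore at most $Ce^{-|k|}$, and we sum over
$k$. \qed

\sub{c). Proof of Theorem 0.3 in the presence of fixed points}

By (4.3) and Proposition 4.1, Lemma 3.2 applies for every $\sigma\leq-d-2$, with an absolute
constant $C_0$. The construction leading to (3.8) is thus available for these $\sigma$.

Put $\sigma_2=-d-2$. We have $\eta'=V'-2\Psi'$, while $|V'|\leq1/2$ on $(-\infty,-d]$ and
$\int_{-\infty}^{-d}\Psi'^2d\sigma\leq1$. Hence $e^{\eta(\sigma_2)}\asymp1$. Choose
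$\sigma_1<\sigma_2$ with $\eta(\sigma_1)=\eta(\sigma_2)-2\log p$. Then (3.10) holds, and
$e^{\eta(\sigma_1)}\asymp p^{-2}$.

At $\sigma_1$, Dirichlet's approximation theorem provides integers $1\leq m\leq p-1$ and $n$
with $|m\tau_0(t)+n|\leq1/p$, where $t$ is the circle chosen in (3.8). The corresponding loop
is noncontractible, so
\[
\sys(M,g)\leq C\big(p\,e^{U(\sigma_1)}+p^{-1}e^{\Psi(\sigma_1)}\big)
\leq C\,p\,e^{U(\sigma_1)} .
\]
At $\sigma_2$ we take $m=1$ and the best $n$, which gives
$\sys(M,g)\leq Ce^{\Psi(\sigma_2)}$. On the other hand, (4.2) shows that
\[
H(\sigma_1)\leq p^{-1}e^{-U(\sigma_1)},\qquad H(\sigma_2)\geq-e^{-\Psi(\sigma_2)} .
\]
So (3.11) holds, and Corollary 2.3 gives (0.3). Together with Section 3, this proves
Theorem 0.3. \qed

\hd{Remark 4.2.} A nontrivial finite group acting freely and orthogonally on $S^3$ has a
nontrivial cyclic subgroup of index at most $12$, as one reads off from the list in [O].
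Killing fields lift to covers, and passing to a cover does not decrease the systole. Hence
(0.3) holds for every spherical space form with $p=|\pi_1|\geq2$, again for metrics with
$R\geq6$ and a nonzero Killing field.

\hd{Remark 4.3.} By Proposition 3.1 (1), a metric on $L(p,1)$ with $R\geq6$ which is invariant
under the Hopf action has $\sys\leq C/p$. In particular, no torus invariant construction can
give Theorem 0.1 without a factor depending on $q$.

\end{document}
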